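\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=0.8in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}\newcommand{\HH}{\mathbb H}\newcommand{\rH}{\mathrm H}
\newcommand{\sO}{\mathscr O}\newcommand{\sC}{\mathscr C}\newcommand{\sD}{\mathscr D}
\newcommand{\sL}{\mathscr L}\newcommand{\sA}{\mathscr A}\newcommand{\sE}{\mathscr E}
\newcommand{\cV}{\mathcal V}\newcommand{\cP}{\mathcal P}\newcommand{\bC}{\mathbf C}
\newcommand{\sfF}{\mathsf F}\newcommand{\sft}{\mathsf t}
\newcommand{\fm}{\mathfrak m}\newcommand{\tc}{\mathtt c}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Hom}{Hom}
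\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rank zero for Rankin--Selberg products]{The Bloch--Kato conjecture in rank zero for ordinary Rankin--Selberg products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bloch--Kato conjecture in rank zero, in both directions, for ordinary cuspidal representations of $\GL_n\times\GL_{n+1}$ over a CM field with sufficiently regular interlacing weights, under hypotheses on the residual representations. No self-duality is assumed. We also bound the length of the Selmer group by the valuation of a modular symbol. The proof uses congruences and tame deformations in place of an Euler system.
\end{abstract}

\maketitle
\tableofcontents

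\section{Introduction}

Let $F/F^+$ be a CM extension of number fields. The deformation theory of Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZa} was developed for their work \cite{LTXZZb} on the Beilinson--Bloch--Kato conjecture. For conjugate self-dual representations of $\GL_n\times\GL_{n+1}$ of minimal weight, they show there that a nonzero central $L$-value forces the Selmer group to vanish at admissible primes. The conjecture predicts an equivalence, in every weight and without self-duality. In this article, we prove this equivalence for ordinary representations of sufficiently regular interlacing weights.

We assume that $F$ contains an imaginary quadratic field $F_0$ and that $F^+\neq\Q$, and we fix
\begin{itemize}
\item regular algebraic cuspidal representations $\Pi_0$ of $\GL_n(\A_F)$ and $\Pi_1$ of $\GL_m(\A_F)$, where $n,m\geq2$ and $n\neq m$;
\item a prime $p$ and an isomorphism $\mathbb C\simeq\overline\Q_p$, hence Galois representations $\rho_0,\rho_1$ attached to $\Pi_0,\Pi_1$.
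\end{itemize}
We suppose that $V=\rho_0\otimes\rho_1$ has weight $-1$, so that $L(0,V)$ is the central value of the Rankin--Selberg $L$-function. We also suppose that $p$ is \emph{suitable} (Definition \ref{de:suitable}). The main requirements are that $p$ splits completely in $F$, that $\Pi_0,\Pi_1$ are ordinary at $p$, and that their residual representations are generic and have large image. Let $V^\circ\subseteq V$ be a stable lattice.

\begin{theorem}\label{th:main}
Let $m=n+1$. Suppose that at every place above $p$, the Hodge--Tate weights of $\rho_0^\vee$ interlace those of $\rho_1$, and neither $0$ nor $1$ is a Hodge--Tate weight of $V$. Then
\begin{enumerate}
\item $L(0,V)\neq0$ if and only if $\rH^1_f(F,V)=0$.
\item The length of $\rH^1_f(F,V/V^\circ)$ is at most the valuation of every integral modular symbol of $V$ (Definition \ref{de:symbol}).
\end{enumerate}
\end{theorem}

One implication holds in all distinct ranks, and without interlacing.

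\begin{theorem}\label{th:converse}
Suppose that $0$ is not a Hodge--Tate weight of $V$ at any place above $p$. If $L(0,V)=0$, then $\rH^1_f(F,V)\neq0$.
\end{theorem}

For RACSDC (regular algebraic conjugate self-dual cuspidal) representations $\pi_0,\pi_1$ of ranks $n,n+1$, take $\Pi_0=\pi_0|\det|^n$ and $\Pi_1=\pi_1$. Then $L(0,V)=L(\frac12,\pi_0\times\pi_1)$, and the weight condition in Theorem \ref{th:main} says that the Harish-Chandra parameters of $\pi_0^\vee$ and $\pi_1$ interlace at distance at least $\frac52$. This excludes the minimal weight, so the theorem of \cite{LTXZZb} is not a special case of ours. Note also that a given pair is not known in general to have an ordinary prime.

Results in the direction of \cite{LTXZZb}, such as those of Kato \cite{Kato} and Kings--Loeffler--Zerbes \cite{KLZ}, rest on special classes on Shimura varieties. For general $\Pi_0,\Pi_1$, no motive is known to realize $V$. Patching does treat adjoint Selmer groups without self-duality \cite{CGH,AHTW}, but the $L$-value there is not central. In the converse direction, the closest works are those of Skinner--Urban \cite{SU}, Bella\"iche--Chenevier \cite{BC} and Wan \cite{Wan} on standard $L$-functions of unitary groups.

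Our proof has three steps.
\begin{enumerate}
\item The denominator of an Eisenstein class for $\GL_{n+m}$ divides a power of the determinant $\sC$ of a Selmer complex, up to auxiliary factors and uniformly in tamely ramified twists. To see this, we glue classes along two faces of the boundary of the Shimura variety of $\mathrm U(n+m,n+m)$.
\item Pairing this class with a cusp form on $\GL_{n+m+1}$ shows that the function $\sL$ interpolating the twisted $L$-values essentially divides a power of $\sC$.
\item We construct a family of twists over which $\sC$ is \emph{prime} and $\sL$ has a trivial zero. The divisibility then reverses.
\end{enumerate}
Step (1) uses the method of Ribet and Wiles in the form given in \cite{BC}. It borrows the degree shifting of \cite{ACC}, including the use of central units. The comparison of Eisenstein denominators with $L$-values and Selmer groups goes back to Harder \cite{HP}; see also \cite{Ber}. The family in (3) comes from Taylor--Wiles patching of Mazur--Tate elements, and $\sL$ is akin to the horizontal $p$-adic $L$-functions of Kriz--Nordentoft \cite{KN}.

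Section \ref{ss:2} contains the Galois-theoretic preparation. Section \ref{ss:3} proves the congruence theorem behind step (1). Section \ref{ss:4} deduces the two theorems.

\subsubsection*{Notations and conventions}
\begin{itemize}
\item Put $N=n+m$, $f=[F^+:\Q]$, $d=N^2f$, $b_r=\binom r2f$ and $b=b_N$. Complex conjugation is $\tc$, and $\Gamma_L$ is the absolute Galois group of a field $L$.
\item $\sO$ is the ring of integers of a large finite extension of $\Q_p$, with residue field $k$. Lengths and valuations are taken over $\sO$. A bar denotes reduction to $k$.
\item $\Fr_v$ is a geometric Frobenius, and corresponds to a uniformizer in class field theory. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$; on $\Q_p^\times$ it satisfies $\epsilon(p)=1$.
\item $L$-functions omit the archimedean factors. A superscript omits further factors.
\end{itemize}

\section{Preparation}\label{ss:2}

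\subsection{Suitable primes}

In this subsection, we state our hypotheses.

For a regular algebraic cuspidal representation $\Pi$ of $\GL_r(\A_F)$, let $\rho$ be the Galois representation attached to $\Pi|\det|^{(1-r)/2}$ in \cite{HLTT,Sch}. We call such $\rho$ \emph{automorphic}. When $p$ splits completely, the infinitesimal character gives integers $h_{w,1}<\dots<h_{w,r}$ for $w\mid p$, which we call the Hodge--Tate weights. The sum $h_{w,i}+h_{w^\tc,r+1-i}$ is a constant, the weight $\wt\rho$. The $L$-function of a tensor product of two automorphic Galois representations means the corresponding shifted Rankin--Selberg $L$-function. The values $L(0,V)$ and $L(1,V^\vee)$ are complex conjugates, as are their local factors.

We call $\Pi_i$ \emph{polarized} if it is a twist of an RACSDC representation by an algebraic Hecke character. Let $S_0$ be the set of places above $p$ or above a rational prime at which $F$, $\Pi_0$ or $\Pi_1$ ramifies.

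\begin{definition}\label{de:suitable}
The prime $p$ is \emph{suitable} if the following hold.
\begin{description}
\item[(S1)] $p>2N$, $p$ splits completely in $F$, and $\Pi_0,\Pi_1$ are unramified and ordinary above $p$.
\item[(S2)] Form the direct sum of $\bar\rho_0$, $\bar\rho_1$, and those $\bar\rho_i^\tc$ for which $\Pi_i$ is not polarized. In some bases, its image contains the product $\mathsf G$ of the groups $\SL(\mathbb F_p)$ of the summands.
\item[(S3)] $\bar\rho_0\oplus\bar\rho_1^\vee$ is \emph{generic} at some prime $\ell$ not below $S_0$. That is, $\ell$ splits completely in $F$, and at no place above $\ell$ do two of the Frobenius eigenvalues have ratio $\ell$.
\item[(S4)] For each $w\mid p$, the $\binom Nn$ products of $n$ of the unit roots of $\rho_0\oplus\rho_1^\vee$ at $w$ are distinct in $k$.
\item[(S5)] For $v\in S_0$ not above $p$, we have $\rH^0(F_v,V)=\rH^0(F_v,V^\vee(1))=0$, and $L_v(s,V)$ has no pole at $s=0$.
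\end{description}
\end{definition}

To explain (S4), note that by (S1--S3) and \cite[Corollary 5.5.2]{ACC}, $\rho_i|_{\Gamma_{F_w}}$ is upper triangular, its $j$-th diagonal character being an unramified twist of $\epsilon^{-h_{w,j}}$. The \emph{unit roots} are the values of these characters at $p$. Condition (S4) implies that the $N$ unit roots are distinct in $k$. If both $\Pi_i$ are polarized, then (S5) is automatic by \cite{Car}.

From now on, $p$ is suitable and $0$ is not a Hodge--Tate weight of $V$. Let $F^{\rm sol}$ be the maximal prosolvable extension of $F$. Being perfect, $\mathsf G$ lies in the image of $\Gamma_{F^{\rm sol}}$. We may therefore fix $g_0\in\Gamma_{F^{\rm sol}}$ without the eigenvalue $1$ on $\bar V\oplus\bar V^\tc$.

\subsection{Selmer complexes}

In this subsection, we recall how Selmer groups are presented by matrices. Let $\sfF$ be $F$ or $F^+$, and $S$ a finite set of finite places of $\sfF$ containing those above $p$.

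A \emph{Selmer datum} is a representation $W$ of $\Gamma_\sfF$ on a finite free $\sO$-module, unramified outside $S$, with $\Gamma_{\sfF_v}$-stable direct summands $W_v^+$ for $v\mid p$, such that
\begin{itemize}
\item $\bar W$ and $\bar W'=\bar W^\vee(1)$ have no invariants;
\item for $v\mid p$, the local $\rH^0$ and $\rH^2$ of $\bar W_v^+$ and of $\bar W/\bar W_v^+$ vanish;
\item for the other $v\in S$, the groups $\rH^i(\sfF_v,W)$ are finite.
\end{itemize}
Let $Q$ be a finite set of primes outside $S$, $\Delta$ a finite abelian $p$-group, and $\Lambda=\sO[\Delta]$. Let $\kappa\colon\Gamma_\sfF\to\Delta\subseteq\Lambda^\times$ be unramified outside $Q$ and trivial on the decomposition groups at $S$. Write $\bC_Q(W\kappa)$ for the Selmer complex \cite{Nek} with the local conditions $W_v^+$ above $p$, $\rH^1(\sfF_v,W)[-1]\otimes\Lambda$ at the other $v\in S$, and no condition at $Q$.

This complex is perfect and commutes with base change. The group $\rH^1(\bC_Q\otimes^{\mathbf L}k)$ is a Selmer group $\Sel_Q\subseteq\rH^1(\sfF,\bar W)$. Let $\Sel'_Q\subseteq\rH^1(\sfF,\bar W')$ be the dual Selmer group, whose classes are trivial at $Q$. By Poitou--Tate duality, $\bC_Q\otimes^{\mathbf L}k$ lives in degrees $1,2$, and there is an exact sequence
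\begin{equation}\label{eq:pt}
0\to(\Sel'_Q)^\vee\to\rH^2(\bC_Q\otimes^{\mathbf L}k)\to\bigoplus_{q\in Q}\rH^2(\sfF_q,\bar W)\to0.
\end{equation}
Thus $\bC_Q(W\kappa)$ is represented by a matrix $B\colon\Lambda^a\to\Lambda^{a'}$ with entries in the maximal ideal, where
\begin{equation}\label{eq:euler}
a-a'=\sum_{v\mid p}\rk W_v^+-\sum_{v\mid\infty}\rk\rH^0(\sfF_v,W).
\end{equation}
If $a=a'$, we put $\det\bC_Q(W\kappa)=\det B$, which is defined up to a unit.

\begin{lem}\label{le:selmer}
\begin{enumerate}
\item There is $c$, depending only on $W$ and $S$, with the following property. Let $C$ be a finitely generated $\Lambda$-module and $D$ an $a\times a$ minor of $B$. Then $p^cD$ kills every class in $\rH^1(\sfF,W\kappa\otimes_\Lambda C)$ that is unramified outside $S\cup Q$ and comes from $W_v^+$ for all $v\mid p$.
\item Suppose that $a=a'$. Adding to $Q$ a prime $q\notin S$ at which $\kappa$ is unramified multiplies the determinant by $\det(1-\Fr_q\mid W(-1)\kappa)$.
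\end{enumerate}
\end{lem}

\begin{proof}
For (1), a fixed power of $p$ kills the local complexes at the places of $S$ prime to $p$. The corresponding multiple of the class lifts to $\ker(B\colon C^a\to C^{a'})$, which is killed by $D$. For (2), the cone of the map between the two Selmer complexes is $1-\Fr_q$ acting on $W(-1)\kappa$, in degrees $1,2$.
\end{proof}

We call $q$ \emph{acyclic} for $W$ if $\rH^*(\sfF_q,\bar W)=0$. Adding such a prime to $Q$ does not change $\bC_Q\otimes^{\mathbf L}_\Lambda\sO$.

For $w\mid p$, let $V_w^+$ be the subrepresentation of $V^\circ$ with negative Hodge--Tate weights. Suppose that the conditions in (S5) hold on $S\supseteq S_0$. By (S4), no graded piece of $\bar V|_{\Gamma_{F_w}}$ is $1$ or $\bar\epsilon$. Hence $V^\circ$ is a Selmer datum, and its local conditions are those of Bloch--Kato. The involution $h\mapsto-1-h$ exchanges the Hodge--Tate weights at $w$ and $w^\tc$, so $a=a'$. It follows that
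\begin{equation}\label{eq:length}
\operatorname{length}\rH^1_f(F,V/V^\circ)=\operatorname{val}\det\bC_\emptyset(V^\circ),
\end{equation}
and that both sides are finite exactly when $\rH^1_f(F,V)=0$.

\subsection{Tame deformations}\label{ss:tame}

In this subsection, we show that tame twists make the linear terms of $B$ independent.

Let $\sfF^{\rm Kum}$ be generated by all $p$-power roots of all elements of $\sfF$. Let $\Sigma\supseteq S\cup Q$ be a finite set generating the class group, and let $M\geq1$. Suppose that $q\notin\Sigma$ splits in the field generated by all $p^M$-th roots of the $\Sigma$-units. Class field theory gives a character
\[
\kappa_q\colon\Gamma_\sfF\to\Z/p^M
\]
that is totally ramified at $q$, unramified elsewhere, and trivial at $\Sigma$. Its value at another prime $v$ is, up to a unit, the power residue symbol at $q$ of a generator of $v$ in the ring of $\Sigma$-integers.

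If $q$ is acyclic, the first order deformation of $\bar W$ by $\kappa_q$ has a connecting map $\Sel_Q\to\rH^2(\bC_Q\otimes^{\mathbf L}k)$. This map is the linear term of $\bar B$ in the direction $\kappa_q$. Since $\kappa_q$ is trivial at $Q$, it is by \eqref{eq:pt} a bilinear form $\partial_q$ on $\Sel_Q\times\Sel'_Q$.

\begin{lem}\label{le:linear}
Suppose that $\bar W$ is absolutely irreducible and not isomorphic to $\bar W'$. Let $L/\sfF$ be a Galois extension containing $\sfF^{\rm Kum}$ and splitting $\bar W$, such that a central element of $\Gal(L/\sfF)$ acts on $\bar W$ and $\bar W'$ by scalars different from $1$. Let $g\in\Gamma_{\sfF^{\rm Kum}}$ have no eigenvalue $1$ on $\bar W$. Then the $\partial_q$ span the space of bilinear forms on $\Sel_Q\times\Sel'_Q$. We may restrict here to primes of degree one, outside a given finite set, whose Frobenius agrees with $g$ on a given finite Galois subextension of $L$.
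\end{lem}

\begin{proof}
Choose cocycles $x_i$ and $y_j$ giving bases of $\Sel_Q$ and $\Sel'_Q$. The class $x_i\cup y_j\in\rH^2(\sfF,k(1))$ is locally trivial everywhere, hence trivial. Write $x_i\cup y_j=\mathrm d\varphi_{ij}$, and enlarge $\Sigma$ so that the cochains $\varphi_{ij}$ are unramified outside it.

The number $\partial_q(x_i,y_j)$ is the Poitou--Tate pairing of $\kappa_q\cup x_i$ with $y_j$. We compute it using $\kappa_q\cup x_i\cup y_j=-\mathrm d(\kappa_q\cup\varphi_{ij})$. The local terms at $\Sigma$ vanish because $\kappa_q$ does. At $q$, the cocycle $x_i$ is the coboundary of $\xi_i=(\Fr_q-1)^{-1}x_i(\Fr_q)$. Thus
\[
\partial_q(x_i,y_j)=\pm\operatorname{inv}_q\bigl(\kappa_q\cup(\varphi_{ij}-\xi_i\cup y_j)\bigr).
\]
Up to a nonzero scalar independent of $i,j$, this equals $R_{ij}(\Fr_q)$, where
\[
R_{ij}(h)=\varphi_{ij}(h)-\langle(h-1)^{-1}x_i(h),y_j(h)\rangle.
\]
For $s,s'\in\Gamma_L$, all $x_i$ and $y_j$ vanish on the commutator $[s,s']$. Therefore
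\begin{equation}\label{eq:commutator}
R_{ij}(g[s,s'])-R_{ij}(g)=\pm\bigl(\langle x_i(s),y_j(s')\rangle-\langle x_i(s'),y_j(s)\rangle\bigr).
\end{equation}
By the Chebotarev density theorem, the span of the $\partial_q$ contains these matrices.

The central element shows that restriction to $\Gamma_L$ is injective on $\rH^1$. By Schur's lemma, the vectors $((x_i(s))_i,(y_j(s))_j)$ for $s\in\Gamma_L$ then span all of $\bigoplus_i\bar W\oplus\bigoplus_j\bar W'$ over $k$. The right side of \eqref{eq:commutator} is bilinear in two such vectors, so its values span all matrices.
\end{proof}

\subsection{An auxiliary twist}\label{ss:twist}

In this subsection, we twist away two unwanted Selmer groups.

For a finite order character $\psi$ of $\Gamma_{F^+}$ unramified above $p$, choose lattices in
\[
\alpha=\rho_0\otimes\psi,\qquad\beta=\rho_1^\vee\otimes\psi,\qquad\alpha^*=\alpha^{\tc,\vee}(1),\qquad\beta^*=\beta^{\tc,\vee}(1).
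\]
Then $V^\circ=\Hom(\beta,\alpha)$. Put $W_1=\Hom(\beta^*,\alpha)$ and $W_2=\Hom(\alpha^*,\alpha)$.

For $w\mid p$, let $\nu_{w,1},\dots,\nu_{w,N}$ be the diagonal characters of $\alpha\oplus\beta$ in order of increasing Hodge--Tate weight, and let $I_w$ be the set of indices belonging to $\alpha$. Define $\nu^*_{w,i}$ likewise for $\alpha^*\oplus\beta^*$. Since neither $0$ nor $-1$ is a Hodge--Tate weight of $V$, we have $I_{w^\tc}=\{N+1-i\mid i\in I_w\}$. Hence $I_w$ is also the set of indices belonging to $\alpha^*$. Moreover,
\begin{equation}\label{eq:count}
e_w+e_{w^\tc}=nm,\qquad\text{where }e_w=\#\{i<j\mid i\in I_w,\ j\notin I_w\}.
\end{equation}
For $W\in\{V^\circ,W_1,W_2\}$, let $W_w^+$ consist of the maps that strictly lower the index in the ordinary filtrations. These modules have ranks $e_w$, $e_w$ and $\binom n2$, and the first is $V_w^+$.

Fix a finite Galois extension $L_0/F^+$ that contains $F(\mu_p)$ and splits $\bar\rho_0,\bar\rho_1$.

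\begin{proposition}\label{pr:twist}
There exist $\psi$ and a finite set $S=S^\tc\supseteq S_0$, with no place above $\ell$, such that
\begin{enumerate}
\item $\psi$ is unramified outside $S\setminus S_0$, and the places of $S\setminus S_0$ have degree one and satisfy the conditions in (S5);
\item $\bar\psi$ has prime order $\ell'>2N$ not dividing $p[L_0:F^+]$, and is nontrivial at all places above $p\ell$;
\item for $i=1,2$, $W_i$ is a Selmer datum and $\rH^1(\bC_\emptyset(W_i))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a prime $\ell'$ as in (2) that does not divide the class number $h_+$ of $F^+$. Let $S_1$ be the set of places of $F^+$ below $S_0$ or above $\ell$. By Kummer theory over $L_0(\mu_{\ell'})$, there is a prime of $F^+$ of degree one, with Frobenius $g_0$ in $L_0(\mu_{\ell'})$, modulo which all units are $\ell'$-th powers but no generator of $v^{h_+}$ with $v\in S_1$ is. We obtain a character $\psi_1$ of order $\ell'$, ramified only at this prime and nontrivial at every $v\in S_1$.

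First put $\psi=\psi_1$. Choose $\zeta\in\Gamma_{L_0F^{\rm Kum}}$ with $\psi_1(\zeta)\neq1$. It acts on $\bar W_i$ and $\bar W_i'$ by the distinct nontrivial scalars $\bar\psi_1(\zeta)^{\pm2}$. Every decomposition group on which $\psi_1$ is nontrivial likewise contains an element acting by nontrivial scalars. So the $W_i$ are Selmer data.

We claim that $\Ind_F^{F^+}(W_1\oplus W_2)$ is a direct sum of residually absolutely irreducible Selmer data with $a\leq a'$. By (S2), and since $\max(n,m)\geq3$, the representation $\bar W_1$ is absolutely irreducible and not isomorphic to $\bar W_1^\tc$. Its induction has $a=a'$ by \eqref{eq:count}. The induction of $W_2=\alpha\otimes\alpha^\tc(-1)$ is the sum of its two Asai extensions, compatibly with the local conditions. On these, the eigenspaces of a complex conjugation have ranks $\binom n2$ and $\binom{n+1}2$, so $a\leq a'$ by \eqref{eq:euler}. They are residually absolutely irreducible if $\Pi_0$ is not polarized.

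If $\Pi_0$ is polarized, each Asai extension is the sum of a character and an extension of a twist of $\operatorname{ad}^0\rho_0$, and the latter contains the local conditions. By the sign theorem \cite{BCsign}, the character lies in the larger eigenspace. Both summands again have $a\leq a'$, which proves the claim.

Apply Lemma \ref{le:linear} to each summand, with $\sfF=F^+$, $Q=\emptyset$, $L=L_0F^{\rm Kum}F(\psi_1)$ and $g=g_0\zeta$. Let $\kappa$ be the product of the resulting characters. Their primes are acyclic for all summands. For each summand, the entries of $\bar B$ have independent linear terms, so an $a\times a$ minor has a nonzero leading form of degree $a$. If $p^M$ exceeds the sum of these degrees, the product of the minors is nonzero in $\Lambda$. It is therefore nonzero at some character $\chi$ of $\Delta$.

Take $\psi=\psi_1\cdot(\chi\circ\kappa)^{1/2}$, with the square root of $p$-power order, and add all primes used to $S$. Then (2) and (3) hold. The new places satisfy the conditions in (S5) by the choice of $g_0$.
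\end{proof}

We fix $\psi$, $S$ and $\zeta$ as above. A \emph{tame twist} consists of
\begin{itemize}
\item a finite set $Q$ of primes of $F$ of degree one, outside $S$ and prime to $\ell$, with $Q\cap Q^\tc=\emptyset$ and $\bar\psi(\Fr_q)\neq1$ for $q\in Q$;
\item characters $\kappa_\alpha,\kappa_\beta\colon\Gamma_F\to\Delta$, unramified outside $Q$ and trivial at $S$.
\end{itemize}
The primes in $Q\cup Q^\tc$ are acyclic for $W_1,W_2$. We can thus choose $a\times a$ minors for $\bC_{Q\cup Q^\tc}(W_1\kappa_\alpha\kappa_\beta^\tc)$ and $\bC_{Q\cup Q^\tc}(W_2\kappa_\alpha\kappa_\alpha^\tc)$ whose product $\sD\in\Lambda$ has, at the trivial character, a finite valuation independent of the tame twist. Put
\begin{equation}\label{eq:lambda}
\lambda=p\cdot\sD\cdot\det\bC_{Q\cup Q^\tc}(V^\circ\kappa_\alpha\kappa_\beta^{-1})\in\Lambda.
\end{equation}
Below, $c$ denotes a positive integer, which may change from line to line and \emph{depends on the tame twist only through $|Q|$}.

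\section{Congruence}\label{ss:3}

\subsection{Ordinary cohomology}

In this subsection, we collect the facts that we need about locally symmetric spaces.

Let $G$ be a product of restrictions to $\Q$ of groups $\GL_r/F$ and $\mathrm U(r,r)/F^+$. Write $X_r$ and $\tilde X_r$ for the locally symmetric spaces of these two groups. They are oriented, of dimensions $r^2f-1$ and $2r^2f$. The group $G(\Q_p)$ is a product of general linear groups; let $TU$ be its upper triangular Borel subgroup.

Let $Y$ be a locally closed union of Borel--Serre strata, $K^p$ a neat tame level, and $A$ a finite smooth $\sO[K^p\times T(\Z_p)]$-module. The \emph{ordinary cohomology} of $Y$ is its cohomology at level $K^pT(\Z_p)U(\Z_p)$ with coefficients in $A$, with the $U_p$-operators inverted. It carries actions of $T(\Q_p)$ and of the spherical Hecke operators at the places of hyperspecial level above primes split in $F_0$. The \emph{labels} of a character $(\mu_{w,i})$ of $T(\Q_p)$ are the characters $\mu_{w,i}\epsilon^{1-i}$. We write $\rH_!$ for the image of $\rH_c\to\rH$.

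\begin{description}
\item[(H1)] If $T(\Z_p)$ acts on $A$ by the lowest weight of an algebraic representation with lattice $\cV$, then ordinary cohomology is the ordinary part of the cohomology at Iwahori level with coefficients in $\cV\otimes A$ \cite[\S5.2]{ACC}.
\item[(H2)] A maximal ideal in the cohomology of $X_r$ has a semisimple Galois representation \cite{Sch}. If this is absolutely irreducible, then $\rH_c=\rH$ after localization \cite[Theorem 4.2]{NT}. The localized rational cohomology is then cuspidal \cite[Theorem 2.4.10]{ACC}. A cohomological cuspidal representation contributes exactly in the degrees $b_r,\dots,b_r+rf-1$.
\item[(H3)] At a maximal ideal that is generic at $\ell$, we have $\rH^i(\tilde X_r,A)=0$ for $i<r^2f$ and $\rH^i_c(\tilde X_r,A)=0$ for $i>r^2f$. See \cite{CS} and \cite[Theorem 1.3]{Kos}; general $A$ reduces to constant coefficients by the Hochschild--Serre spectral sequence and duality.
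\item[(H4)] At such an ideal, the ordinary part of $\rH^{r^2f}_!(\tilde X_r,\overline\Q_p)$, at any finite level containing $U(\Z_p)$ with an Iwahori decomposition, is Hecke semisimple. Each eigensystem has a Galois representation, pure of weight $2r-1$. Above $p$, it is upper triangular with the labels on the diagonal and Hodge--Tate weights $0,\dots,2r-1$. At our levels, it is unramified outside $S\cup Q\cup Q^\tc$.
\end{description}
For (H4), interior classes come from the discrete spectrum, and genericity excludes Speh blocks from their base change \cite{Shin}. One then applies \cite{Car} and \cite[Theorem 2.4]{Tho}, as in \cite[Theorem 2.3.3 and \S5.4]{ACC}.

Let $P\subseteq G$ be a standard parabolic subgroup with Levi factor $G_P$. A \emph{shuffle} is a total ordering of the coordinates of each factor of $G(\Q_p)$ that respects the order inside every block of $G_P$. Its \emph{shift} is the number of pairs $(i,j)$ such that $i$ lies in an earlier block than $j$ and precedes $j$. If a block is followed by $a$ further coordinates, we twist its Galois representations and labels by $\epsilon^{-a}$. The Satake transform then corresponds to direct sum.

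\begin{lem}\label{le:cells}
Let $Y_P$ be a locally closed union of strata for $G_P$, and $Y$ the corresponding union of strata in the closed $P$-face for $G$. The compactly supported ordinary complex of $Y$ is a direct sum indexed by $P(\A^{\infty,p})\backslash G(\A^{\infty,p})/K^p$. Each summand has a finite filtration indexed by the shuffles. The piece of a shuffle is the compactly supported ordinary complex of $Y_P$, with degrees raised by the shift and labels arranged according to the shuffle. All this is functorial in $A$ and in the excision triangles for $Y_P$.
\end{lem}

\begin{proof}
This is the computation of \cite{Hau} and \cite[\S5.3]{ACC}, which we recall. At infinite level, the complex of $Y$ is parabolically induced from that of $Y_P$; compare \cite[\S4.1]{CN}. The direct sum is the Mackey decomposition, and the filtration is the Bruhat filtration at $p$. In the cell of a Weyl element $x$, only the orbit $PxU(\Z_p)$ survives inversion of the $U_p$-operators. By Shapiro's lemma, it contributes the ordinary complex of $Y_P$ together with the cohomology of $U'=U(\Z_p)\cap x^{-1}U_Px$, where $U_P$ is the unipotent radical of $P$. The group $U'$ acts trivially, and its dimension is the shift. The $U_p$-operators are nilpotent on its cohomology below the top degree. In the top degree they act by the product of $\epsilon^{-1}\circ\delta$ over the roots $\delta$ of $U'$, which gives the rule for the labels.
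\end{proof}

\subsection{Congruences with cusp forms}

In this subsection, we bound the congruences between $\alpha\oplus\beta\oplus\beta^*\oplus\alpha^*$ and cusp forms on $\mathrm U(N,N)$.

Put $X=X_N$ and $\tilde X=\tilde X_N$. At the places of $S$ prime to $p$, we fix for both groups the principal congruence subgroups of one sufficiently deep $\tc$-stable level. Take a tame twist. At $q\in Q$, we take the matrices that are block lower triangular modulo $q$, of type $(n,m)$ in $\GL_N(F_q)$ and of type $(n,m,N)$ in $\mathrm U(N,N)\simeq\GL_{2N}(F_q)$. Applying $\kappa_\alpha\circ\det$ and $\kappa_\beta\circ\det$ to the first two blocks defines a character $\kappa_Q$ of these groups. At the remaining places prime to $p$, the levels are hyperspecial.

Let $\T$ and $\tilde\T$ be the abstract Hecke algebras over $\Lambda$, including $T(\Q_p)$. Let $\phi\colon\T\to\Lambda$ be given by $\alpha\kappa_\alpha\oplus\beta\kappa_\beta$ and the character $\mu$ with labels $\nu_{w,i}$. Let $\fm$ be the maximal ideal containing its kernel. For a finite $\Lambda$-module $A$, we write $\HH(-,A)$ for the ordinary cohomology with coefficients in $A\otimes\kappa_Q^{-1}\mu^{-1}$, localized at $\fm$.

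For the unitary group, we twist all Galois representations and labels by $\epsilon^N$. At one place $w$ above each $p$-adic place of $F^+$, consider the labels
\begin{equation}\label{eq:order}
\nu^*_{w,1},\ \nu_{w,1},\ \nu^*_{w,2},\ \nu_{w,2},\ \dots,\ \nu^*_{w,N},\ \nu_{w,N}.
\end{equation}
The induced ordering at $w^\tc$ has the same shape. Take $e\in\{1,2\}$. At one chosen $w$, exchange $\nu^*_{w,j}$ and $\nu_{w,j}$ for $e$ indices $j\notin I_w$. The result is a shuffle for the Siegel parabolic, of shift $b+e$. Together with the representations
\[
\sigma_1=\alpha\kappa_\alpha,\qquad\sigma_2=\beta\kappa_\beta,\qquad\sigma_3=\sigma_2^{\tc,\vee}(1),\qquad\sigma_4=\sigma_1^{\tc,\vee}(1),
\]
it defines $\tilde\phi\colon\tilde\T\to\Lambda$, a maximal ideal $\tilde\fm$, and groups $\HH(-,A)$ for the unitary group. The map $\tilde\phi$ is the composite of $\phi$ with the Satake map $\tilde\T\to\T$ of this shuffle. By Proposition \ref{pr:twist}(2), the ideal $\tilde\fm$ is generic at $\ell$, the $\bar\sigma_i$ are pairwise nonisomorphic, and the $2N$ unit roots at each $w$ are distinct in $k$.

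\begin{proposition}\label{pr:cusp}
Let $A'$ be an extension of two coefficient systems of the above kind, on which the tame level acts by $\kappa_Q^{-1}$. There is $\tilde\sft\in\tilde\T$ that kills $\HH^d_!(\tilde X,A')$ and satisfies $\tilde\phi(\tilde\sft)=\lambda^c$, with $c$ independent of $A'$.
\end{proposition}

\begin{proof}
Shrink the level at $Q$ and in the torus at $p$ so that $A'$ becomes constant. Let $H$ be the ordinary part of $\rH^d_!(\tilde X,\sO)_{\tilde\fm}$ at that level. By (H3), $H$ is torsion free, and corestriction maps $H\otimes A'$ onto $\HH^d_!(\tilde X,A')$. Let $\mathsf T$ be the image of $\tilde\T$ in $\operatorname{End}(H\otimes\Lambda)$, which we may assume to be nonzero. It is a reduced local ring, finite flat over $\sO$. Let $J\subseteq\mathsf T$ be the image of $\ker\tilde\phi$. It suffices to show that $\lambda^c\in J$.

By (H4) and \cite[Theorem 1.4.4]{BC}, the image of $\mathsf T[\Gamma_F]$ in the product of the Galois representations is a generalized matrix algebra. Its off-diagonal blocks are matrices over finite torsion free $\mathsf T$-modules $B_{ij}$, for $i\neq j$ in $\{1,2,3,4\}$. Modulo $J$, the trace is $\sum_i\tr\sigma_i$. Hence $B_{ij}B_{ji}\subseteq J$, and the diagonal blocks modulo $J$ are the $\sigma_i$ \cite[Proposition 1.5.1]{BC}. Put
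\[
C_{ij}=B_{ij}\Big/\Bigl(JB_{ij}+\sum_{l\neq i,j}B_{il}B_{lj}\Bigr).
\]
The $(i,j)$ block defines a class $x_{ij}\in\rH^1(F,\Hom(\sigma_j,\sigma_i)\otimes C_{ij})$, unramified outside $S\cup Q\cup Q^\tc$. A linear map on $C_{ij}$ that kills $x_{ij}$ is zero. Indeed, a coboundary relation extends linearly to $\mathsf T[\Gamma_F]$, and evaluation at the $i$-th idempotent shows that the bounding matrix is zero.

In particular, the number of generators of $C_{ij}$ is bounded by the dimension of a residual cohomology group, hence in terms of $|Q|$. A product $B_{i_0i_1}B_{i_1i_2}\cdots$ with a repeated index is a multiple of $J$. By Nakayama's lemma, the number of generators of $B_{ij}$ is therefore also bounded in terms of $|Q|$.

For $w\mid p$, a Frobenius corresponding to $p$ has residually distinct eigenvalues. It gives idempotents $\eta_1,\dots,\eta_{2N}$ in the algebra, and (H4) shows that $\eta_ig\eta_l=0$ for $i>l$ and $g\in\Gamma_{F_w}$. The extension defined by $x_{1j}$ thus has a stable filtration in the order of the labels. By \eqref{eq:order}, this means that $x_{12}$, $x_{13}$, $x_{14}$ satisfy the local conditions of $V^\circ$, $W_1$, $W_2$. Lemma \ref{le:selmer}(1) gives $\lambda^cC_{1j}=0$. We apply this three times. As any four indices from $\{2,3,4\}$ contain a repetition, we obtain
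\begin{equation}\label{eq:row}
\lambda^{3c}B_{1j}\subseteq JB_{1j}\qquad(j=2,3,4).
\end{equation}

Finally, we show that $\bigoplus_jB_{1j}$ is a faithful $\mathsf T$-module. Otherwise, one of the Galois representations in (H4) has a constituent lifting $\bar\alpha$. After our twist by $\epsilon^N$, its determinant is pure of weight $-n$. Its Hodge--Tate weights at $w$ are those in the positions $2i$, namely $2i-1-N$ for $i\in I_w$. At $w^\tc$ they are the negatives of these. So the determinant has weight $0$, a contradiction.

The Cayley--Hamilton theorem, applied to \eqref{eq:row}, now puts a bounded power of $\lambda$ in $J$.
\end{proof}

\subsection{An annihilation theorem}

In this subsection, we transfer Proposition \ref{pr:cusp} to $\GL_N$.

Let $P\subseteq\GL_N$ be the standard parabolic of type $(n,m)$, and $\partial_P$ its stratum. Let $\partial_P^\circ\subseteq\partial_P$ be the open and closed part over the identity double coset at $Q$. Put
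\[
Y=X\cup\partial_P,\qquad Y^\circ=X\cup\partial_P^\circ,\qquad i_0=d-2-b=b+Nf-2.
\]

\begin{theorem}\label{th:annihilation}
For every finite $\Lambda$-module $A$, there is $\sft\in\T$ with $\phi(\sft)=\lambda^c$ that kills the image of
\[
\HH^{i_0}_c(Y^\circ,A)\to\HH^{i_0}(X,A).
\]
Here $c$ is independent of $A$.
\end{theorem}

\begin{proof}
Since $f\geq2$, there is a totally positive unit $\varepsilon$ of $F^+$ of infinite order. We take it close to $1$ at $S$. Fix a continuous homomorphism $\theta\colon T(\Z_p)\to\Z_p$ with $\theta(\varepsilon)\neq0$. Cup product with $\theta$ is the connecting map of an extension $A'$ of our coefficient system by itself, and commutes with the Hecke operators. Take $e\in\{1,2\}$ and put $i=d-1-b-e$.

\emph{Step 1. The element $\tilde\sft$ of Proposition \ref{pr:cusp} kills $\theta\cup\HH^{d-1}(\partial\tilde X,A)$.}

Take $y\in\HH^{d-1}(\partial\tilde X,A)$. By (H3), its coboundary in $\HH^d_c(\tilde X,A)$ lifts to some $z\in\HH^d_c(\tilde X,A')$. Since $\tilde\sft z$ vanishes in $\HH^d(\tilde X,A')$, it is the coboundary of some $y'\in\HH^{d-1}(\partial\tilde X,A')$. As $\HH^{d-1}(\tilde X,A)=0$, the class $y'$ lifts $\tilde\sft y$. Hence $\theta\cup\tilde\sft y=0$.

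\emph{Step 2. For $y\in\HH^i_c(Y^\circ,A)$, the image of $p^cy$ in $\HH^i(X,A)$ comes from $\HH^{d-1}(\partial\tilde X,A)$.}

Let $\tilde Y$ be the part of the closed Siegel face corresponding to $Y$. In Lemma \ref{le:cells}, take the identity double coset, and localize the spherical Hecke algebra of $\GL_N$ at $\fm$. The center of $\GL_N(F_w)$ then has a single residual eigencharacter, determined by $\det(\bar\alpha\oplus\bar\beta)$. The labels $\bar\nu_{w,j}$ carry the factor $\bar\psi$, whereas the $\bar\nu^*_{w,j}$ carry $\bar\psi^{-1}$. By Proposition \ref{pr:twist}(2), only our shuffle survives at $\tilde\fm$. So $\HH^i_c(Y,A)$ is a direct summand of $\HH^{d-1}_c(\tilde Y,A)$. Compatibly, $\HH^i(X,A)$ is a direct summand of $\HH^{d-1}$ of the closed Siegel face.

Let $\tilde Z$ be the stratum of the maximal parabolic with Levi factor $\GL_n\times\mathrm U(m,m)$. The set $\tilde Y\cup\tilde Z$ is open in $\partial\tilde X$, and meets the closed Siegel face in $\tilde Y$. It is therefore enough to lift $p^cy$ to $\HH^{d-1}_c(\tilde Y\cup\tilde Z,A)$. The obstruction lies in $\HH^d_c(\tilde Z,A)$. It is obtained by restricting $y$ to the stratum with Levi factor $\GL_n\times\GL_m$, and applying the connecting map in the closed face of $\tilde Z$.

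By (H2), and since $n\neq m$, the restriction of $y$ belongs to the maximal ideal $(\bar\alpha,\bar\beta)$ for $\GL_n\times\GL_m$. The connecting map commutes with the Hecke algebra of $\GL_n\times\mathrm U(m,m)$. Thus the obstruction belongs to the ideal $(\bar\alpha,\bar\beta\oplus\bar\beta^*)$. It is also supported on the identity double coset at $Q$. We show that $p^c$ kills this summand of $\HH^d_c(\tilde Z,A)$.

The residual central character of $\GL_n$ again selects a single shuffle, now by Proposition \ref{pr:twist}(2) and (S4). In it, the first and last blocks occupy the positions of $\alpha$ and $\alpha^*$. By \eqref{eq:order}, each $p$-adic place of $F^+$ contributes $2e_w+2e_{w^\tc}+\binom n2$ to the shift. By \eqref{eq:count}, the total shift is $2nmf+b_n$.

The level of $\GL_n$ at $Q\cup Q^\tc$ is hyperspecial, and multiplication by $\kappa_\alpha\circ\det$ removes the twist from its coefficients. The levels of the Levi factor at $S$ run through a fixed finite set. At the cost of a fixed power of $p$, we may replace them by product subgroups. By the K\"unneth formula and (H1), the Levi complex is then $C_1\otimes^{\mathbf L}_\sO C_2$. Here $C_1$ belongs to a fixed finite list of perfect complexes coming from $X_n$, and by (H2) its cohomology above degree $b_n+nf-1$ is finite. The complex $C_2$ comes from $\tilde X_m$, and by (H3) it has no cohomology above degree $m^2f$. Since
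\[
(2nmf+b_n)+(b_n+nf-1)+m^2f=d-1,
\]
a fixed power of $p$ kills the cohomology in degree $d$.

\emph{Step 3. Removal of $\theta$.}

Write $\bar y$ for the image of $y$ in the cohomology of $X$. Steps 1 and 2, for $e=1$ and $e=2$, give $\sft$ with $\phi(\sft)=\lambda^c$ such that $\sft(\theta\cup\bar y)=0$ for all $y$ of degree $i_0$ or $i_0-1$.

The real powers of $\varepsilon$ in the center at infinity define a circle action on the Borel--Serre compactification. It preserves $Y^\circ$ and commutes with the Hecke correspondences. Our coefficient system is equivariant for it, because $\kappa_Q\mu(\varepsilon)=1$ by the reciprocity law for $\det(\sigma_1\oplus\sigma_2)$. Integration along the orbits gives a Hecke equivariant operator $\mathrm i$ of degree $-1$, and
\[
\mathrm i(\theta\cup\bar y)+\theta\cup\overline{\mathrm iy}=\pm\theta(\varepsilon)\bar y.
\]
Hence $\theta(\varepsilon)\sft\bar y=0$ in degree $i_0$. As $p$ divides $\lambda$, a multiple of $\theta(\varepsilon)\sft$ has the required properties.
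\end{proof}

\section{Divisibility}\label{ss:4}

\subsection{Eisenstein classes}

In this subsection, we bound the denominators of Eisenstein classes and prove Theorem \ref{th:converse}.

Let $\cV$ be the lattice that (H1) attaches to $\mu^{-1}$. We now work at Iwahori level with the dual coefficients $\cV^\vee\otimes\Lambda\kappa_Q$, and let $\T$ act by transposed operators. Then $\phi$ corresponds to $\check\alpha\kappa_\alpha^{-1}\oplus\check\beta\kappa_\beta^{-1}$, where $\check\alpha=\alpha^\vee(1-N)$ and $\check\beta=\beta^\vee(1-N)$. Note that $\check\alpha\otimes\check\beta^\vee=V^\vee$.

Let $\alpha',\beta'$ be finite order twists of $\check\alpha,\check\beta$. Let $I$ be the corresponding representation induced from $P$, and $I'$ the one induced from the standard parabolic of type $(m,n)$. The Hodge--Tate weights of $\alpha'\oplus\beta'$ are distinct, and are in opposite orders at $w$ and $w^\tc$. Hence $I_\infty\simeq I'_\infty$ is irreducible, generic and cohomological, with lowest degree $b$. The eigenspace of $\alpha'\oplus\beta'$ in the boundary cohomology of degree $b$ is $I^\infty\oplus I'^\infty$ \cite[\S5]{Rag}.

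\begin{lem}\label{le:eisenstein}
Let $y\in\rH^b(X,\cV^\vee\otimes\mathbb C)$, at any level, have the eigenvalues of $\alpha'\oplus\beta'$. Then $y$ is represented by Eisenstein series. Suppose that $y|_{\partial_P}=\bigotimes\Phi_v$, with $\Phi_v$ the normalized spherical vector outside a finite set $\Sigma$. Then the Whittaker functions of these series, multiplied by $L^\Sigma(1,\alpha'\otimes\beta'^\vee)$, are the products of the Jacquet integrals at $\Sigma\cup\infty$ with the normalized spherical Whittaker functions outside $\Sigma$.
\end{lem}

\begin{proof}
The representation $I'$ is induced at the point $s=\frac12$ in the positive chamber. As $n\neq m$, its Eisenstein series and its intertwining operator $\mathrm M\colon I'\to I$ are holomorphic there \cite{MW}. The image of the global cohomology in $I^\infty\oplus I'^\infty$ is the graph of $\mathrm M$ \cite[\S5]{Rag}. Indeed, it contains the graph, and the same construction for the dual data gives equality by Poincar\'e duality. No discrete automorphic representation has these eigenvalues \cite{MW}, so restriction to the boundary is injective on the eigenspace. Thus $y$ is the Eisenstein class of some $\Phi'$ with $\mathrm M\Phi'=\bigotimes\Phi_v$.

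For generic $s$, the last assertion follows from the functional equation of Eisenstein series and the formula for their Whittaker coefficients \cite[Chapter 7]{Sha}. Both sides are holomorphic at our point.
\end{proof}

For $(\alpha',\beta')=(\check\alpha,\check\beta)$, fix $\Phi=\bigotimes\Phi_v\in I^\infty$ that is spherical outside $S$ and has nonzero local Whittaker functions. For $w\mid p$, we take $\Phi_w$ to be the Iwahori eigenvector with the eigenvalues $\phi$. This is allowed, because the principal series $I_w$ is irreducible by (S4). We choose the level at $S$ to fix $\Phi$. After scaling, $\Phi$ is an integral class on $\partial_P$, and an exact eigenvector for the Hecke operators of the Levi factor and those at $p$.

For a tame twist, multiplication by the function $(\kappa_\alpha^{-1}\circ\det)\otimes(\kappa_\beta^{-1}\circ\det)$ on the Levi factor turns $\Phi$ into a $\phi$-eigenvector
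\[
\Phi_Q\in\rH^b(\partial_P^\circ,\cV^\vee\otimes\Lambda\kappa_Q).
\]
Let $\tau_q$ be a generator of tame inertia at $q$, and put $\delta_q=\kappa_\alpha\kappa_\beta^{-1}(\tau_q)$.

\begin{proposition}\label{pr:class}
There is $y_Q\in\rH^b(X,\cV^\vee\otimes\Lambda\kappa_Q)$ that is a $\phi$-eigenvector for the spherical operators after inverting $p$, and whose restriction to $\partial_P^\circ$ is $\lambda_Q\Phi_Q$, where
\begin{equation}\label{eq:lambdaQ}
\lambda_Q=C_0\,\lambda^c\prod_{q\in Q}\prod_{j=1}^n(1-\delta_q^j).
\end{equation}
Here $C_0\in\sO$ is nonzero and independent of the tame twist.
\end{proposition}

\begin{proof}
The obstruction to extending $\Phi_Q$ lies in $\rH^{b+1}(Y^\circ,\partial_P^\circ)_\fm$. By Lefschetz duality, it is detected by the pairings of $\Phi_Q$ with the restrictions of classes in $\HH^{i_0}_c(Y^\circ,A)$, where $A$ runs over the finite submodules of the Pontryagin dual of $\Lambda$. By (H2), we have $\HH_c(\partial_P^\circ,A)=\HH(\partial_P^\circ,A)$, so these restrictions depend only on the images in $\HH^{i_0}(X,A)$. By Theorem \ref{th:annihilation}, $\lambda^c\Phi_Q$ extends to a class $y$ in the localization at $\fm$.

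It remains to remove the other eigensystems. The spherical operators act semisimply on the rational boundary cohomology at $\fm$. An eigensystem consists of a character of $\Delta$ and a pair of automorphic representations $(\alpha',\beta')$ congruent to $(\check\alpha,\check\beta)$. Since the two residual representations are irreducible and distinct, lifting idempotents shows that $\tr\alpha'(g)$ and $\tr\beta'(g)$ are given by Hecke operators for every $g\in\Gamma_F$. The same then holds for $\det\alpha'(g)$. Consider the operator
\[
\prod_{q\in Q}\prod_{j=1}^n\bigl(\det(\alpha'\kappa_\alpha)(\tau_q)-\delta_q^j\bigr).
\]
The double cosets at $q$ are indexed by the number $j\leq\min(n,m)$ of coordinates exchanged between the two blocks. On the $j$-th one, the central character of $\GL_n$ gives $\det(\alpha'\kappa_\alpha)(\tau_q)=\delta_q^j$. So for a system that survives this operator, every $\delta_q$ is nontrivial, and $\alpha'\kappa_\alpha$ and $\beta'\kappa_\beta$ come from cuspidal representations unramified at $Q$. The pair $(\alpha'\kappa_\alpha,\beta'\kappa_\beta)$ therefore lies in a finite list independent of the tame twist.

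For each member of this list other than $(\check\alpha,\check\beta)$, choose an operator $\tr(\alpha'\kappa_\alpha)(g)-a$ or $\tr(\beta'\kappa_\beta)(g)-a$, with $a\in\sO$, that kills it but not $(\check\alpha,\check\beta)$. Let $\mathsf s\in\T$ be the product of all these operators and the displayed one. Then $\phi(\mathsf s)=C_0\prod_{q,j}(1-\delta_q^j)$. For every spherical operator $\mathsf h$, the class $(\mathsf h-\phi(\mathsf h))\mathsf sy$ is rationally interior.

Rational interior cohomology at $\fm$ is cuspidal, since the constituents of a residual automorphic representation have equal ranks. The contragredient of a cuspidal representation occurring here contributes to $\rH^{i_0}_!(X,\cV\otimes\Lambda\kappa_Q^{-1})_\fm$ by (H2). Apply Theorem \ref{th:annihilation} to $A=\Lambda/p^j$ and let $j\to\infty$. By compactness, some $\sft$ with $\phi(\sft)=\lambda^c$ kills this group. We take $y_Q=\sft\mathsf sy$.
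\end{proof}

\begin{proof}[Proof of Theorem \ref{th:converse}]
Suppose that $\rH^1_f(F,V)=0$, and take $Q=\emptyset$ and $\Delta=1$. Then $\lambda\neq0$ by \eqref{eq:length}. By Proposition \ref{pr:class}, a nonzero multiple of $\Phi$ extends to an eigenclass. The Jacquet integrals of $\Phi$ are nonzero, so Lemma \ref{le:eisenstein} gives $L^S(1,V^\vee)\neq0$. Hence $L(0,V)\neq0$.
\end{proof}

\subsection{Modular symbols}

In this subsection, we relate $\lambda_Q$ to $L$-values. From now on, the hypotheses of Theorem \ref{th:main} are in force.

Let $\gamma$ be automorphic of dimension $r+1$. Let $\rho$ be automorphic of dimension $r$, or a sum as in Lemma \ref{le:eisenstein}. Suppose that
\begin{equation}\label{eq:interlace}
h_{w,j}(\gamma)\leq h_{w,j}(\rho)<h_{w,j+1}(\gamma)\qquad\text{for all $w$ and $j$.}
\end{equation}
Then the coefficient systems of $\gamma^\vee(-r)$ and $\rho$ have a nonzero $\GL_r$-invariant pairing, which we take to be integral on chosen lattices. Take integral classes $z\in\rH^{b_{r+1}}_c(X_{r+1})$ and $y\in\rH^{b_r}(X_r)$, at compatible neat levels, that belong rationally to $\gamma^\vee(-r)$ and $\rho$. Integrating $z\cup y$ over $X_r\times\mathbb R_{>0}$ gives $\cP(z,y)\in\sO$.

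This number is a Rankin--Selberg integral. It unfolds to the product of $L(0,\gamma^\vee\otimes\rho)$ with normalized local zeta integrals of the Whittaker functions of $z$ and $y$. The archimedean factor is nonzero for all generic cohomological representations satisfying \eqref{eq:interlace}, tempered or not \cite[Theorem 1.6(b)]{JLS}. At a finite place, a nonzero Whittaker function of $y$ has a nonzero zeta integral for some choice of $z$, by the theory of the Kirillov model.

\begin{definition}\label{de:symbol}
An \emph{integral modular symbol of $V$} is a number $\cP(z,y)$ for $r=n$, $\gamma=\rho_1$ and $\rho=\rho_0^\vee(1)$.
\end{definition}

A nonzero integral modular symbol exists exactly when $L(0,V)\neq0$. Let $\sO'$ be the ring of integers of the maximal unramified extension of $\sO[1/p]$.

\begin{lem}\label{le:kirillov}
Let $Q$ be a finite set of primes outside $S$ at which $z$ is spherical. There is a functional $\cP_Q(z,-)$, with values in $\sO'$, on the integral cohomology of $X_r$ of principal level $Q$, with the following property. On classes $y$ as above, it is the Rankin--Selberg integral in which the local integral at each $q\in Q$ is replaced by the value at $1$ of the Whittaker function of $y$.
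\end{lem}

\begin{proof}
For $1\leq i\leq r$, average over the unipotent matrices with entries in $q^{-a_i}$ in column $i+1$, against the inverse of the Whittaker character. This multiplies the restriction of a Whittaker function to $\GL_i$ by the characteristic function of the matrices with last row congruent to $(0,\dots,0,1)$ modulo $q^{a_i}$. Apply these operators to $z$ in turn, with $1\leq a_1\ll\dots\ll a_r$. They have coefficients in $\Z[1/\mathrm Nq]$ extended by roots of unity of order prime to $p$, so the new class is integral over $\sO'$.

Let $K'$ be the set of lower triangular matrices whose $i$-th row is congruent to that of $1$ modulo $q^{a_i}$. By induction on $i$, the new Whittaker function on $\GL_r(F_q)$ equals $1$ on $K'$ and vanishes outside its upper unipotent translates. Pair the new class with $y$ at a deep principal level. The local integral is the value at $1$ of the Whittaker function of $y$ times a power of $\mathrm Nq$, and we divide by this unit.
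\end{proof}

We now choose an automorphic $\gamma$ of dimension $N+1$ and weight $\wt\check\alpha+2=\wt\check\beta+3$ that satisfies \eqref{eq:interlace} for $\rho=\check\alpha\oplus\check\beta$. At one place $w$ from each conjugate pair, put $h_{w,j}(\gamma)=h_{w,j}(\rho)$ for $j\leq N$, and take $h_{w,N+1}(\gamma)$ large. At $w^\tc$, condition \eqref{eq:interlace} then asks that $h_{w,j+1}(\rho)-h_{w,j}(\rho)$ be at least $2$ if the $j$-th weight belongs to $\check\alpha$, and at least $3$ if it belongs to $\check\beta$. This holds because the weights of $\check\alpha$ and $\check\beta$ alternate, and those of $V$ avoid $\{-2,-1,0,1\}$. A representation $\gamma$ with these weights is obtained by automorphic induction of an algebraic Hecke character of a cyclic CM extension of degree $N+1$.

This choice does not involve $\psi$, so we may assume that the field $L_0$ of \S\ref{ss:twist} splits $\bar\gamma$. The values $L(0,\gamma^\vee\otimes\check\alpha)$ and $L(0,\gamma^\vee\otimes\check\beta)$ are taken at $1$ and $\frac32$ in the unitary normalization. They are nonzero, and their local factors are finite \cite{Sha}.

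Suppose that $L(0,V)\neq0$. We fix
\begin{itemize}
\item a nonzero integral modular symbol $\cP(z,y)$ of $V$;
\item an integral class $z_1$ for $\gamma^\vee(-N)$ whose local zeta integrals against $\Phi$ are nonzero;
\item an integral class $z_0$ for $\gamma^\vee(-N)$ and an integral Eisenstein class $y_0$ for $\check\alpha\oplus\check\beta$ with $\cP(z_0,y_0)\neq0$. These exist because the Eisenstein series of $I'$ have nonzero Whittaker coefficients.
\end{itemize}
Let $\Sigma=\Sigma^\tc\supseteq S$ be a finite set that contains the levels of these classes and generates the class group.

Let $Q$ be as in a tame twist and disjoint from $\Sigma$. Let $\kappa\colon\Gamma_F\to\Delta$ be unramified outside $Q$ and trivial at $\Sigma$. We regard characters $\chi$ of $\Delta$ as Hecke characters through $\kappa$. Multiplying classes by $\kappa\circ\det$, we define elements of $\sO'[\Delta]$ by
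\[
\sL=\cP_Q(z,y\kappa),\qquad\sA=\cP_Q(z_0,y_0\kappa).
\]
By Lemma \ref{le:kirillov},
\begin{equation}\label{eq:interpolation}
\sL(\chi)=\cP(z,y)\frac{L^Q(1,V^\vee\chi)}{L(1,V^\vee)}.
\end{equation}
The number $\sA(1)$ is $\cP(z_0,y_0)$ times Euler factors at $Q$. These are units, because $\bar\psi(\Fr_q)$ has order $\ell'$.

Let $\lambda_1$ and $\lambda_2$ be the elements \eqref{eq:lambdaQ} for $(\kappa_\alpha,\kappa_\beta)=(\kappa^{-1},1)$ and $(1,\kappa^{-1})$. Let $\iota$ be the involution inverting $\Delta$.

\begin{proposition}\label{pr:divisibility}
There are $J_1,J_2\in\sO'[\Delta]$ and a nonzero constant $C$, independent of $Q$ and $\kappa$, such that
\[
J_1J_2\,\sL\sL^\iota=C\,\lambda_1\lambda_2\,\sA(1)\,\sA.
\]
\end{proposition}

\begin{proof}
Put $A_\alpha(\chi)=L^Q(0,\gamma^\vee\otimes\check\alpha\chi)$, and define $A_\beta(\chi)$ likewise. Write $\doteq$ for equality up to a nonzero constant independent of $Q$ and $\chi$. Then $\sA(\chi)\doteq A_\alpha(\chi)A_\beta(\chi)$.

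Take the class $y_Q$ of Proposition \ref{pr:class} for the first twist. Translate it at each $q\in Q$ by the Weyl element at which the Jacquet integral becomes an integral over the unipotent radical $\bar U_P$ opposite to $P$. Let $J_1$ be the value of $\cP_Q(z_1,-)$ on the result. We claim that
\begin{equation}\label{eq:J}
J_1(\chi)\sL(\chi)\doteq\lambda_1(\chi)A_\alpha(\chi)A_\beta(1).
\end{equation}
If $\chi$ is unramified at some $q\in Q$, then $\lambda_1(\chi)=0$, and $y_Q(\chi)=0$ by its construction. Suppose that $\chi$ is ramified at every $q\in Q$. The space of vectors of $I_q$ on which the level acts by the prescribed character is then a line. It is spanned by the function supported on $P(F_q)\bar U_P(O_{F_q})$ whose value at $1$ is the twisted spherical vector. The Jacquet integral of this function at the Weyl element is $1$. Thus the restriction of $y_Q(\chi)$ to all of $\partial_P$ is $\lambda_1(\chi)\Phi_Q(\chi)$, extended by zero. Its components at $\Sigma$ do not depend on $\chi$. Now \eqref{eq:J} follows from Lemmas \ref{le:eisenstein} and \ref{le:kirillov} and from \eqref{eq:interpolation}.

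In the same way, the second twist gives $J_2$ with $J_2(\chi)\sL(\chi^{-1})\doteq\lambda_2(\chi)A_\alpha(1)A_\beta(\chi)$. We multiply the two identities.
\end{proof}

\subsection{A prime Selmer determinant}

In this subsection, we construct the family of twists and finish the proof of Theorem \ref{th:main}.

The groups $\Sel_\emptyset$ and $\Sel'_\emptyset$ of $V^\circ$ have the same dimension $h$. If $h=0$, then \eqref{eq:length} is zero, so we assume $h\geq1$.

Let $L$ be the compositum of $F^{\rm sol}$ with the fields cut out by the $\rho_i$ and $\rho_i^\tc$. One of $n,n+1$ is even, so $\mathsf G$ has a central element of order $2$ acting on $\bar V$ by $-1$. Lift it to an element of order $2$ in $\Gal(L/F^{\rm sol})$. The lift acts by scalars on all $\rho_i$ and $\rho_i^\tc$, so it is central in $\Gal(L/F)$. Since $n+1\geq3$, restriction to $\mathsf G$ shows that $\bar V$ and $\bar V'$ have no common constituent, even over $\mathbb F_p$. In particular, Lemma \ref{le:linear} applies to $V^\circ$ and $L$.

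For a primitive root $\xi$ modulo $p$, the pair
\[
\operatorname{diag}(\xi^n,\xi^{-n},1,\dots,1)\in\SL_n(\mathbb F_p),\qquad\operatorname{diag}(\xi^{-n},\xi,\dots,\xi)\in\SL_{n+1}(\mathbb F_p)
\]
has $1$ as a simple eigenvalue on $\bar V$. Lift it to $\Gamma_{F^{\rm sol}}$, multiply by $\zeta$, and let $g_1\in\Gamma_F$ be the prime-to-$p$ part of the product. Then $g_1$ fixes $F^{\rm Kum}$, satisfies $\bar\psi(g_1)\neq1$, and has $1$ as a simple eigenvalue on both $V$ and $\bar V$. All residual cocycles are coboundaries on the closed subgroup that it generates.

Fix a nonzero $x\in\Sel_\emptyset$. It is nonzero on $\Gamma_L$. As there are no common constituents, it remains nonzero on the subgroup of $\Gamma_L$ killed by $\Sel'_\emptyset$, and its values there span $\bar V$. Choose $s$ in this subgroup with $x(s)\notin(g_1-1)\bar V$.

For each $M\geq1$, we now choose primes $q_0,\dots,q_r$ of degree one, with distinct residue characteristics different from $\ell$, together with characters $\kappa_{q_i}$ modulo $p^M$ as in \S\ref{ss:tame}. Here $r=2+h(h+1)$.
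\begin{itemize}
\item The Frobenius at $q_0$ agrees with $g_1s$ on $V^\circ/p^M$, on $L_0F(\psi)$, on the $p^M$-th roots of the $\Sigma$-units, and on the cocycles in $\Sel_\emptyset$ and $\Sel'_\emptyset$.
\item The Frobenius elements at $q_1$ and $q_2$ approximate $g_0\zeta\tau_{q_0}\tau_{q_0^\tc}$ and $g_0\zeta\tau_{q_0}$, respectively. Then $\kappa_{q_1}$ takes unit values at $q_0$ and $q_0^\tc$, while $\kappa_{q_2}$ takes a unit value at $q_0$ and vanishes at $q_0^\tc$.
\item The primes $q_3,\dots,q_r$ come from Lemma \ref{le:linear}, with $Q=\{q_0\}$, $g=g_0\zeta$, and $\Sigma$ enlarged by $q_0,q_0^\tc$. Their forms $\partial_{q_i}$ are a basis.
\end{itemize}
To check the number of primes, note that all classes in $\Sel'_\emptyset$ are trivial at $q_0$. Hence $\dim\Sel'_{\{q_0\}}=h$, and $\dim\Sel_{\{q_0\}}=h+1$ by \eqref{eq:pt}. Thus $\Sel_{\{q_0\}}$ contains a class ramified at $q_0$, as well as the class $x$, which is unramified and nonzero there. It follows that
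\begin{equation}\label{eq:onto}
\Sel_{\{q_0\}}\to\rH^1(F_{q_0},\bar V)\simeq\rH^1(F_{q_0},k)\simeq k^2\quad\text{is surjective.}
\end{equation}
For $i\geq1$, the primes $q_i$ and $q_i^\tc$ are acyclic for $V^\circ$.

Put $Q=\{q_0,\dots,q_r\}$, $\Delta=(\Z/p^M)^{r+1}$, $\kappa=(\kappa_{q_i})_i$ and $Z_i=\kappa(\tau_{q_i})-1$. Fix a nonprincipal ultrafilter on the integers $M$. Let $\sO_\infty$ be the inverse limit over $j$ of the ultrapowers of $\sO'/p^j$, which is a complete discrete valuation ring unramified over $\sO$. Taking limits of coefficients gives a ring homomorphism
\[
\prod_M\sO'[\Delta]\to R=\sO_\infty[[Z_0,\dots,Z_r]].
\]
We keep the same names for the limits of our elements. Let $\sC\in R$ be the limit of $\det\bC_Q(V^\circ\kappa^{-1})$. Let $u$ be the limit of $\kappa(\Fr_{q_0})-1$, for a Frobenius killed by $\kappa_{q_0}$. Then
\[
u=(1+Z_1)^{a_1}(1+Z_2)^{a_2}-1\qquad\text{with }a_1,a_2\in\Z_p^\times.
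\]

\begin{proposition}\label{pr:prime}
The element $\sC$ is prime in $R$.
\end{proposition}

\begin{proof}
It is the determinant of a matrix of size $h+1$ with entries in the maximal ideal. We consider the linear terms of this matrix over the residue field. Let the first row correspond to the quotient $\rH^2(F_{q_0},\bar V)$ in \eqref{eq:pt}. Its linear term is the local cup product with $\kappa$. This pairing is perfect on $\rH^1(F_{q_0},k)$. By \eqref{eq:onto}, the row is therefore $(Z_0,u_1,0,\dots,0)$ in a suitable basis, where $u_1$ is the linear term of $u$.

By the choice of $q_3,\dots,q_r$, the linear forms $Z_0$, $u_1$ and the entries of the other rows are independent. So the leading form of $\bar\sC$ is $Z_0D_1-u_1D_2$, where $D_1,D_2$ are distinct maximal minors of a generic $h\times(h+1)$ matrix. These minors are coprime, so the form is irreducible. Hence $\sC$ is irreducible in the factorial ring $R$.
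\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Theorem \ref{th:converse}, it suffices to prove (2) for the nonzero symbol $\cP(z,y)$.

Modulo $Z_0$, the character $\kappa$ is unramified at $q_0$. In the limit, $\mathrm Nq_0=1$ and $\Fr_{q_0}$ acts on $V$ as $g_1$. So the Euler factors at $q_0$ in \eqref{eq:interpolation} and in Lemma \ref{le:selmer}(2) are unit multiples of $u$. Removing $q_0$ from $Q$ therefore gives
\begin{equation}\label{eq:trivial}
\sL\equiv u\sL',\qquad\sC\equiv u\sC'\pmod{Z_0},
\end{equation}
where $\sL'(0)$ and $\sC'(0)$ are unit multiples of $\cP(z,y)$ and $\det\bC_\emptyset(V^\circ)$. In particular, $\sL$ lies in the prime ideal $\mathfrak p=(Z_0,u)$ and is not divisible by $Z_0$. Choose a prime factor $\mathscr P\in\mathfrak p$ of $\sL$.

Since $\sA(1)$ has constant valuation, the limit of the identity in Proposition \ref{pr:divisibility} shows that $\mathscr P$ divides $\lambda_1\lambda_2\sA$. By \eqref{eq:lambda}, \eqref{eq:lambdaQ} and Lemma \ref{le:selmer}(2), this product is a nonzero constant times a unit times a product of powers of the following elements:
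\begin{itemize}
\item $\sA$ and the two elements $\sD$. They have nonzero constant terms, so they are not in $\mathfrak p$.
\item $Z_1,\dots,Z_r$. They are not in $\mathfrak p$.
\item The Euler factor $\sE$ at $q_0^\tc$, and $\sE^\iota$. Modulo $Z_0$, they are nonzero power series in $Z_1$ alone, so they are not in $\mathfrak p$.
\item $Z_0$. It does not divide $\sL$.
\item $\sC$ and $\sC^\iota$.
\end{itemize}
Thus $\mathscr P$ divides $\sC$ or $\sC^\iota$. Both are prime by Proposition \ref{pr:prime}, so one of them divides $\sL$ in $R$.

We reduce modulo $Z_0$, cancel $u$ in \eqref{eq:trivial}, and take constant terms. As $u^\iota$ is a unit multiple of $u$, we find in either case that $\det\bC_\emptyset(V^\circ)$ divides $\cP(z,y)$. By \eqref{eq:length}, this is (2).
\end{proof}

\end{document}
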